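\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{ques}[lemma]{Question}
\newtheorem{fact}{Fact}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title{Torsion Points on Elliptic Curves Over Number Fields of Prime Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torsion subgroup of an elliptic curve over a number field of degree $d$ is expected to have order at most $d^{1+o(1)}$. We prove a bound of this strength for all elliptic curves over all number fields of prime degree $d \leq D$, apart from at most $D^{2+o(1)}$ fields. In arbitrary degree we prove a similar statement for curves whose conjugates are pairwise non-isogenous. Both follow from a count, valid at every level $N$: up to diamond operators, $Y_1(N)$ has at most $d^2N^{-1+o(1)}$ closed points of degree at most $d \leq N^{1-\eta}$ with pairwise non-isogenous conjugates.
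\end{abstract}

\maketitle
\tableofcontents

\noindent
We put $X = X_1(N)$ and $Y = Y_1(N)$, with the model over $\Q$ classifying pairs $(E,P)$. Let $J$ be the Jacobian of $X$, $g$ its genus, $\delta$ the degree of $j$ on $X$, and $\DD = (\Z/N\Z)^{\times}/\pm 1$ the group of diamond operators. Then $\delta \asymp g \asymp N^2$ for large $N$. For $x \in Y(\overline{\Q})$, $h(x)$ is the absolute logarithmic height of $j(x)$. We write $A \lesssim B$ if $A = O_{\epsilon}(N^{\epsilon}B)$ for every $\epsilon > 0$. Isogenies are taken over $\overline{\Q}$.

\section{Introduction}

\subsection{Motivation}
Let $T(d)$ be the largest order of $E(F)[\tors]$ for an elliptic curve $E$ over a number field $F$ of degree $d$. Merel \cite{Merel} showed that $T(d)$ is finite, and Yap \cite{Yap} has recently found another proof. The explicit bounds of Merel, Oesterl\'e and Parent \cite{Parent99} grow at least exponentially with $d$. For curves with integral $j$-invariant, Hindry and Silverman \cite{HS} obtained $O(d \log d)$, and for CM curves the true upper order is $d\log\log d$ \cite{CP17}. Polynomial bounds are also known in special families, such as curves isogenous to one with rational $j$-invariant \cite{CP18}, \cite{BG}. The basic problem goes back to \cite{HS}.

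\begin{ques}\label{Q}
Is $T(d) = O_{\epsilon}(d^{1+\epsilon})$ for all $\epsilon > 0$?
\end{ques}

Bourdon, Clark and Stankewicz \cite{BCS} found that CM torsion is absolutely bounded in prime degree. Nothing of the kind holds without CM: $Y_1(N)$ has closed points of every degree beyond a constant times $N^2$. So Question \ref{Q} keeps its force in prime degree.

\subsection{The Main Results of the Paper}

\begin{thm}(Prime Degree Theorem Without CM)\label{PRIME}
For each $\epsilon > 0$ there is $C > 0$ such that the following hold. \\
a) For every $D$, all but at most $CD^{2+\epsilon}$ number fields $F$ of prime degree $d \leq D$ satisfy
\[ \#E(F)[\tors] \leq Cd^{1+\epsilon} \quad \text{for every elliptic curve } E_{/F}. \]
b) Over every number field of prime degree $d$ we have $\#E(F)[\tors] \leq Cd^{2+\epsilon}$.
\end{thm}

Call $E_{/F}$ \textbf{separated} if its $[F:\Q]$ conjugates are pairwise non-isogenous. Call a closed point of $Y$ separated if its elliptic curve is separated over the residue field.

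\begin{thm}(Separated Curve Theorem)\label{SEP}
For each $\epsilon > 0$ there is $C > 0$ with the following property. The separated elliptic curves over number fields of degree $d \leq D$ that have a rational point of order $N > Cd^{1+\epsilon}$ have their $j$-invariants in at most $CD^{2+\epsilon}$ Galois orbits. For each of these curves, $N \leq Cd^{2+\epsilon}$.
\end{thm}

\begin{thm}(Counting Theorem)\label{COUNT}
Let $\eta > 0$, let $N$ be large in terms of $\eta$, and let $D \leq N^{1-\eta}$. Up to the action of $\DD$, the number of separated closed points of $Y_1(N)$ of degree at most $D$ is $\lesssim D^2/N$. Such a point, if of degree $d$, has height
\[ N^2/d \ll h(x) \lesssim Nd. \]
\end{thm}

That there are finitely many points in this range follows from Faltings's theorem and gonality bounds \cite{Frey}, \cite{Abr}. That argument does not bound their heights, and uniform Mordell--Lang \cite{GGK} bounds their number only exponentially in the rank of $J(\Q)$.

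These results fall short of answering Question \ref{Q}. We do not show that the exceptional sets are empty, and in composite degree we do not treat curves which are isogenous to a conjugate.

Like Merel's, the proof uses the finiteness of Mordell--Weil groups when $L(f,1) \neq 0$, but it uses no formal immersions. We approximate $L(f,1)$ by a Hecke operator $\Lambda$ with nonnegative coefficients and degree about $N$. For a point of small degree, Kato's theorem then forces many pairs of conjugates $(x,y)$ to have a very negative N\'eron--Tate pairing $\langle \Lambda x,y\rangle$. Such pairs are base points of the small sections of a certain divisor on $X \times X$, and Siegel's lemma limits their number.

The divisor is modelled on Vojta's \cite{Vojta}, and the height formula in Fact \ref{FACT} is Mumford's \cite{Mumford}. Parent \cite{Parent18} earlier combined Mumford's method with the winding quotient to bound heights of quadratic points on $X_0(p)$. Our lower bound for $h(x)$ is a form of Runge's method, cf.\ \cite{BP}. The passage from commutation to modularity in Lemma \ref{SMALL} follows Clozel and Ullmo \cite{CU}.

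\subsection{The Contents of the Paper}
In $\S2$ we estimate heights on $X$ and construct $\Lambda$. In $\S3$ we show that our divisor is nef. In $\S4$ we bound the number of pairs with very negative pairing, and $\S5$ contains the proofs of the main results. From now on $0 < \eta < \frac{1}{10}$ is fixed and $N$ is large in terms of $\eta$.

\section{Heights on $X_1(N)$}

\subsection{Green's Functions}
For $x,y \in X(\overline{\Q})$, let $\langle x,y\rangle$ be the N\'eron--Tate pairing of $x - c$ and $y-c$, where $c$ is a cusp. By Manin--Drinfeld it does not depend on $c$. Let $w_c$ be the width of $c$. There are $\lesssim N$ cusps. The $\#\DD$ cusps $(\mathbb{G}_m/q^{N\Z},q^u)$, $u \in \DD$, are rational and have width $N$; we call them \textbf{wide}.

At a place $v$ of $\Q$ we work on the complex or Berkovich curve over $\C_v$. Let $\nu_v$ be $1/\delta$ times the pullback by $j$ of the uniform measure on $|j| = 1$ (if $v = \infty$) or of the Dirac mass at the Gauss point (if $v = p$). Let $G_v(x,y)$ be the symmetric Green's function of $\nu_v$, with value $+\infty$ on the diagonal and $\nu_v$-mean zero \cite{CR}, \cite{Thuillier}. When applied to algebraic points, $\sum_v$ means the usual weighted sum over the places of a field of definition. The following properties are standard.

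\begin{fact}\label{FACT}
a) $G_v(\cdot,y)$ is superharmonic off $\supp\nu_v$. The function
\[ G_v^0(x,y) = G_v(x,y) - (\log^+|j(x)|_v + \log^+|j(y)|_v)/\delta \]
is harmonic in each variable on $Y \times Y$ minus the diagonal. \\
b) If $\operatorname{div} f = Z - kj^*\infty$ with $Z \geq 0$, and $\|f\| = |f|/\max(1,|j|)^k$, then
\[ \log\|f(x)\|_v = \textstyle\int \log\|f\|_v\,d\nu_v - G_v(x,Z). \]
In particular $\sum_c w_cG_v(x,c) = \log^+|j(x)|_v$. \\
c) For $p \nmid N$, $G_p$ is the local intersection number on the smooth model. \\
d) For $x \neq y$, with $h = 0$ at cusps, we have
$\sum_v G_v(x,y) = (h(x)+h(y))/\delta - \langle x,y\rangle$.
\end{fact}

For d), apply N\'eron's decomposition to $x - j^*(a)/\delta$ and $y - j^*(a')/\delta$, and use b) with $f = j-a$ and $f = j-a'$.

\begin{lemma}\label{LOCAL}
Put $R_p = 1$ and $R_{\infty} = 2000$. There are $r_v \leq 1$, with $r_{\infty} = \frac12$, $r_p = 1$ for $p \nmid 6N$ and $\sum_v \log r_v^{-1} \ll \log N$, such that the following hold. \\
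a) If $j(x) \neq 0,1728,\infty$, then $j$ has an analytic inverse through $x$ on the open disc about $j(x)$ of radius $\rho_v(x) = r_v\min(1,|j(x)|,|j(x)-1728|)$. \\
b) The discs $|j| < r_v$, $|j-1728| < r_v$ and $|j| > R_v$ are disjoint, and their preimages are disjoint unions of discs. Each of these has a coordinate $t$, $|t| < 1$, in which the fibers of $j$ are the orbits of the $e$th roots of unity. Here $e = 3$, $2$, $w_c$ respectively, and $|t|^e$ equals $|j|/r_v$, $|j-1728|/r_v$, $R_v/|j|$ respectively.
\end{lemma}
\begin{proof}
Over $\C$ this is covering space theory. Where $|j|_p > 1$ it follows from Tate's uniformization. For the rest, consider an elliptic curve over a $p$-adic disc, with unit discriminant, whose coefficients are congruent to constants modulo $N^2$ times the maximal ideal. Since $[N]$ has derivative $N$, Newton's lemma extends each $N$-torsion point of one fiber to a section. Apply this to $y^2 = x^3 + tx+1$, to $y^2 = x^3+x+t$, and to $y^2 = x^3 - \frac{27j}{j-1728}(x-2)$. First make a constant change of variables giving the central fiber good reduction; this costs a bounded power of $|6|_p$ in the radius.
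\end{proof}

\begin{lemma}\label{KAPPA}
We have $G_v \geq -\kappa_v$, where $\kappa_v \geq 0$, $\kappa_p = 0$ for $p \nmid N$, and $\sum_v\kappa_v \ll (\log N)/\delta$.
\end{lemma}
\begin{proof}
By the minimum principle in each variable we may assume $x,y \in \supp\nu_v$.

Let $v = \infty$. Let $k_t$ be the heat kernel of $Y(\C)$, let $V \asymp \delta$ be its area, and put $g(x,y) = 2\pi\int_0^{\infty}(k_t(x,y) - 1/V)\,dt$. On $\supp\nu_{\infty}$ we have $k_1(x,x) \ll 1$, by comparison with level one. Selberg's eigenvalue bound \cite{Selberg} therefore gives $|k_t - 1/V| \ll e^{-3t/16}$ for $t \geq 1$. Using $k_t \geq 0$ for $t \leq 20\log N$, we get $g \geq -O((\log N)/\delta)$. Finally
\[ G_{\infty}(x,y) = g(x,y) - \phi(x) - \phi(y) + \textstyle\int\phi\,d\nu_{\infty}, \qquad \phi = \int g(\cdot,y)\,d\nu_{\infty}(y). \]
Here $\delta\phi$ is the corresponding function of level one, so $\phi \ll 1/\delta$ on $\supp\nu_{\infty}$.

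Let $v = p \mid N$. Each point of $\supp\nu_p$ bounds the disc about some cusp $c_0$, and $G_p(x,\cdot)$ is constant on that disc. So it suffices to bound $G_p(x,c_0)$ for $|j(x)| \leq 1$. We use the Siegel functions $g_a$ on $X(N)$, for $0 \neq a \in (\Z/N\Z)^2$ \cite[Ch.\ 2]{KL}. They are integral over $\Z[j]$, and their product is $N$ times a root of unity. At the cusp given by a primitive vector $\pm c$, $g_a$ has order $\frac N2B_2(\{a\cdot c/N\})$. Given a cusp $\pm c'$ of $X(N)$, put
\[ m_a = \frac{4\pi^2}{N^3}\sum_{(k,N)=1}\frac{\mu(k)}{k^2}\cos\frac{2\pi\bar k\,a\cdot c'}{N}, \qquad k\bar k \equiv 1 \pmod N. \]
The Fourier series of $B_2$ shows that $\sum_{a \neq 0}m_a\operatorname{div}g_a$ is $c'$ minus the average of the cusps. Where $|j| \leq 1$ we have $|\sum m_a\log|g_a|_p| \ll N^{-3}\log|N|_p^{-1}$. The pullback of $c_0$ is a sum of $N$ cusps of $X(N)$. Hence on $|j| \leq 1$ the function $G_p(\cdot,c_0)$ is within $O(N^{-2}\log|N|_p^{-1})$ of a constant, and it has mean zero.
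\end{proof}

On a disc of Lemma \ref{LOCAL}b), the minimum principle shows that $G_v+\kappa_v$ is at least the Green's function of the disc. In particular, if $x$ lies in the disc about a cusp $c$, then
\begin{equation}\label{CUSP}
w_c(G_v(x,c)+\kappa_v) \geq \log^+|j(x)|_v - \log R_v.
\end{equation}

\subsection{Two Lower Bounds}

\begin{prop}\label{SELF}
If $x \in Y(\overline{\Q})$ and $h(x) \geq N$, then $\langle x,x\rangle \geq h(x)/7$.
\end{prop}
\begin{proof}
The fiber of $j$ through $x$ is equivalent to a cuspidal divisor. So, with $x'$ running over the other points of this fiber, Fact \ref{FACT}d) gives
\[ \langle x,x\rangle = -\sum_{x'}\langle x,x'\rangle \geq \sum_v\sum_{x'}G_v(x,x') - 2h(x). \]
Suppose $x$ has coordinate $t$ in a disc of Lemma \ref{LOCAL}b). The $e-1$ points $x'$ in that disc contribute at least $(e-1)(\log|t|^{-1} - \kappa_v)$, less $\log e$ if $v$ is infinite. Every other $x'$ contributes at least $-\kappa_v$. Summing over $v$,
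\[ \langle x,x\rangle \geq \left(\tfrac23+\tfrac12+1-2\right)h(x) - \sum_v\frac{\log^+|j(x)|_v}{w_v} - O(\log N). \]
Here the sum is over the places at which $x$ lies in a cusp disc, and $w_v$ is the width of that cusp. By (\ref{CUSP}) and Fact \ref{FACT}d), this sum is at most $\sum_c(h(x)/\delta + \sum_v\kappa_v) + O(1) \lesssim h(x)/N$.
\end{proof}

\begin{prop}\label{RUNGE}
If $x \in Y(\overline{\Q})$ has degree $d \leq N^{1-\eta}$, then $j(x)$ is not integral and $h(x) \gg \delta/d$. In particular $x$ is not a CM point.
\end{prop}
\begin{proof}
At each of the $O(d\log N)$ places $v \mid N\infty$ of $\Q(x)$, the point $x$ lies in at most one cusp disc. Discard these cusps; at least half of the wide cusps remain. By Fact \ref{FACT}b) and (\ref{CUSP}), the sum of $w_c(G_v(x,c)+\kappa_v)$ over the remaining cusps is at most $\delta\kappa_v + \log R_v$. Averaging, we find a wide cusp $c$ for which the places above $N\infty$ contribute $\lesssim 1/\delta$ to
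\[ \textstyle\sum_vG_v(x,c) = h(x)/\delta. \]
Since $c$ is rational, the other places contribute either $0$ or at least $(\log 2)/d$. In the latter case $j(x)$ is not integral and $h(x) \gg \delta/d$.

In the former case $h(x) \lesssim 1$. We rule this out by the argument of \cite{HS}, using the following estimates for N\'eron's local heights $\lambda_v$ from there (see also \cite{Petsche}). For $M$ distinct points, $\sum_{i \neq k}\lambda_v(P_i-P_k)$ is at least $-\frac{M}{12}\log^+|j|_v$ at a finite place, and at least $-O(M(1+\log M+\log^+|j|_v))$ at an infinite place. Moreover, given one infinite place, some $M \geq N/576$ multiples of $P$ have $\lambda_v(P_i-P_k) \geq 1/288$ there for all $i \neq k$. Torsion points have canonical height $0$, so $N \ll d(h(x)+\log N) \lesssim d$. This is a contradiction.
\end{proof}

\subsection{The Operator $\Lambda$}
In the next proof we fix a number $N_1 = N^{1+o(1)}$. An \textbf{admissible operator} is a sum $\sum c_nT_n$ over $n \leq N_1$ prime to $N$, with rational coefficients $0 \leq c_n \leq 1/n$.

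\begin{prop}\label{KATO}
There is an admissible operator $\Lambda_0$ with $c_1 = \frac12$ such that $\langle\Lambda_0Z,Z\rangle \leq 0$ for every $\Q$-rational divisor $Z$ on $X$.
\end{prop}
\begin{proof}
Let $f = \sum a_nq^n$ be a weight $2$ newform of level dividing $N$, with $L(f,1) = 0$. Let $L^{(N)}$ be its $L$-function without the Euler factors at $N$. On the line $\Re s = \frac12$ the functional equation gives $L^{(N)}(f,s) \lesssim N^{1/2}(1+|s|)^2$. Shifting the contour in $\int L^{(N)}(f,1+s)\Gamma(s)U^s\,ds$ to $\Re s = -\frac12$, we obtain
\[ \sum_{(n,N)=1}\frac{a_n}{n}e^{-n/U} \lesssim (N/U)^{1/2}. \]
So for a suitable $U = N^{1+o(1)}$, independent of $f$, this sum is at most $\frac18$ in absolute value. Truncate it at $N_1 = U\log^2N$, approximate the weights from below by rationals, and replace the first weight by $\frac12$. The resulting operator has an eigenvalue with negative real part on every such $f$.

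The $T_n$ with $(n,N) = 1$ are commuting normal operators on $J(\Q)\otimes\C$ for the height pairing. Their eigenvalues are those of newforms $f$ for which $A_f(\Q)$ is infinite. By Kato's theorem \cite[Cor.\ 14.3]{Kato}, all of these have $L(f,1) = 0$.
\end{proof}

\section{Curves on $X \times X$}

We identify $T_n$ with the divisor $\{(x,y) : y \in T_nx\}$, and write $\Delta = T_1$. An admissible operator is a sum $\sum c_{n,u}C_{n,u}$ of distinct irreducible curves. Here $C_{n,u}$ is the cyclic $n$-isogeny correspondence followed by $u \in \DD$, its two degrees are $\psi(n) \lesssim n$, and $\sum_uc_{n,u} \leq 2/n$.

Let $H$ be the sum of the pullbacks of $j^*\infty$ from the two factors. If a curve $C$ has degrees $a,b$ over the two factors, put $|C| = a+b$, so that $H\cdot C = \delta|C|$. A curve in $X \times X$ is \textbf{modular} if it is the closure of the image of $z \mapsto (z,\gamma z)$ for some $\gamma \in \operatorname{GL}_2^+(\Q)$. Let $\ell \ll \log N$ be the least prime not dividing $N$, and put $A_0 = \delta/(300(\ell+1))$.

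\subsection{Correspondences of Small Degree}

\begin{lemma}\label{SMALL}
Let $C$ be a reduced curve in $X\times X$, defined over $\Q$ and containing no fiber. If $|C| < A_0$, then every component of $C$ is modular.
\end{lemma}
\begin{proof}
The operator $T_{\ell}$ is central in $\operatorname{End}_{\Q}(J)$ \cite{Ribet}. So for all $x,x'$ the effective divisors $CT_{\ell}x + T_{\ell}Cx'$ and $T_{\ell}Cx + CT_{\ell}x'$ are linearly equivalent. Their degree is less than $7\delta/800$, which is at most the gonality of $X$ \cite{Abr}. They are therefore equal. Since $C$ contains no fiber, it follows that $CT_{\ell} = T_{\ell}C$.

Let $\mu$ be the hyperbolic measure, and let $a$ and $b$ be the degrees of $C$ over the first and second factor. The measure $C_*\mu$ is absolutely continuous and is fixed by $T_{\ell}/(\ell+1)$. This operator is ergodic, because $\Gamma_1(N)$ and $\operatorname{diag}(1,\ell)$ generate a dense subgroup of $\operatorname{PGL}_2^+(\R)$. Hence $C_*\mu = a\mu$.

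Near a general point of the second factor, let $\rho$ be the density of $\mu$, and let $\rho_1,\ldots,\rho_b$ be the densities of its pullbacks by the branches of $C$. Then $\sum\rho_i = a\rho$, and $\nabla^2\log\rho_i = 2\rho_i$ since the curvature is $-1$. By convexity,
\[ 2\rho = \nabla^2\log\textstyle\sum\rho_i \geq 2\sum\rho_i^2/\sum\rho_i \geq 2a\rho/b. \]
Thus $a \leq b$, and by symmetry $a = b$. Equality forces $\rho_i = \rho$ for all $i$. So each branch is given by an element of $\operatorname{PSL}_2(\R)$. This element commensurates $\Gamma_1(N)$, hence comes from $\operatorname{GL}_2^+(\Q)$.
\end{proof}

\subsection{Intersections of Modular Curves}

\begin{lemma}\label{MODULAR}
If $\Lambda$ is admissible and $C$ is modular with $|C| \leq \delta$, then $\Lambda\cdot C \lesssim N|C|$.
\end{lemma}
\begin{proof}
Let $C$ be given by a primitive integer matrix $\gamma$ of determinant $m$. It covers the image of $X_0(m)$ in $X(1)^2$, so $m \leq \delta^2$. Put $\Gamma = \Gamma_1(N)$ and $\Gamma_{\gamma} = \Gamma\cap\gamma^{-1}\Gamma\gamma$. Then $\Gamma_{\gamma}\backslash\HH$ has area $\ll \delta|C|$. Let $\Omega$ be the set of integer matrices whose first column is $(1,0)$ modulo $N$. The preimage of $T_n$ in $\HH^2$ is the union of the graphs of the $\lambda \in \Omega$ of determinant $n$.

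If $C = C_{n,u}$, then its own term in $\Lambda$ contributes at most $(2/n)C^2 \leq 4\psi(n)^2/n \lesssim |C|$, by the Hodge index theorem. It remains to count intersections with distinct branches.

\smallskip\noindent
Step 1: Interior points. Write $\hat\gamma$ for the adjugate of $\gamma$. The graphs of $\lambda$ and $\gamma$ meet if and only if $t = \tr(\lambda\hat\gamma)$ satisfies $t^2 < 4mn$, and then they meet once, transversally. So we must count $\Gamma_{\gamma}$-orbits of $\lambda \in \Omega$ with given $(t,n)$.

The matrices with these invariants form an affine quadric, homogeneous under $\SL_2$ with an anisotropic torus as stabilizer. We use Siegel's mass formula for such a quadric, with congruence conditions \cite[$\S\S$4--5]{BR}. Up to a bounded factor, it bounds the number of orbits by the covolume of $\Gamma_{\gamma}$ times the product of the local densities. The real density with respect to hyperbolic area is a constant times $\sqrt{4mn-t^2}/m$. The number of orbits is therefore
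\begin{equation}\label{SIEGEL}
\ll \delta|C|\sqrt{n/m}\,\textstyle\prod_p\sigma_p,
\end{equation}
where $\sigma_p$ is the density of solutions in $\Omega$, relative to Haar measure on $M_2(\Z_p)$.

Restrict to $U \leq n < 2U$, and fix one solution $\lambda_0$ in this range, with invariants $(t_0,n_0)$. Write $\lambda = \lambda_0 + \Xi\varpi$ with $\varpi = \operatorname{diag}(N,1)$ and $\Xi \in M_2(\Z)$. Then
\[ t-t_0 = \tr(\Xi\varpi\hat\gamma), \qquad n-n_0 = \tr(\Xi\varpi\hat\lambda_0) + N\det\Xi. \]
Let $\mathcal{A} \supset \Z^2$ be the lattice of $(\xi,\zeta) \in \Q^2$ for which $\xi(t-t_0)+\zeta(n-n_0)$ is a polynomial in $\Xi$ with integer coefficients. Solutions exist only if $(t-t_0,n-n_0)$ lies in the dual lattice of $\mathcal{A}$. A basis $(\xi_1,0)$, $(\xi_2,\zeta_2)$ of $\mathcal{A}$ gives polynomials $P_1$ and $P_2$ that are linearly independent modulo every prime. Here $P_1$ is linear, and $P_2$ is a linear form plus $e\det\Xi$ with $e = N\zeta_2$. Changing variables,
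\[ \textstyle\prod_p\sigma_p = N^{-2}[\mathcal{A}:\Z^2]\prod_p\sigma'_p, \]
where $\sigma'_p$ is the density of the corresponding fiber of $(P_1,P_2)$ on $M_2(\Z_p)$.

If $p \mid e$, then $P_1,P_2$ reduce to independent linear forms, so $\sigma'_p = 1$. Suppose $p \nmid e$. By elementary divisors we may assume $P_1 = m'x_1+x_4$ with $m' \mid Nm$. After eliminating $x_4$ and translating, the fiber becomes $x_2x_3 = R(x_1)$, where $R$ is quadratic with leading coefficient $-m'$. Thus
\[ \sigma'_p = (1-p^{-1})\int_{\Z_p}(1+\operatorname{ord}_pR(x))\,dx \ll 1+\operatorname{ord}_pm'. \]
For $p \nmid 2Nm(t^2-4mn)$ this equals $1+\chi(p)/p$, where $\chi$ is the quadratic character of $t^2-4mn$. As $L(1,\chi) \ll \log N$, we get $\prod_p\sigma'_p \lesssim 1$.

The pairs $(t,n)$ lie in a box of sides $O(\sqrt{mU})$ and $U$. By Poisson summation, their number times $[\mathcal{A}:\Z^2]$ is $\ll U\sqrt{mU}\cdot K$, where $K$ counts the $(\xi,\zeta) \in \mathcal{A}$ with $|\xi| \leq (mU)^{-1/2}$ and $|\zeta| \leq 1/U$. The form
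\[ \det(\xi\varpi\hat\gamma+\zeta\varpi\hat\lambda_0) = N(m\xi^2+t_0\xi\zeta+n_0\zeta^2) \]
is positive definite and integer valued on $\mathcal{A}$, and it is $\ll N/U$ at these points. Hence $K \ll 1+N/U$. By (\ref{SIEGEL}), and since $c_n \leq 1/U$, this range of $n$ contributes $\lesssim |C|(U+N) \lesssim N|C|$. There are $O(\log N)$ dyadic ranges.

\smallskip\noindent
Step 2: Cusps. Fix a cusp of $\Gamma_{\gamma}$, with ramification indices $e_1,e_2$ over the two factors. Move its two images to $\infty$ by elements of $\SL_2(\Z)$. The relevant $\lambda$ become $\pm\left(\begin{smallmatrix}A&B\\0&D\end{smallmatrix}\right)$ with $A,D > 0$ and $AD = n$. The condition $\lambda \in \Omega$ says that $\lambda$ carries one fixed primitive vector $(v_1,v_2)$ modulo $N$ to another. Put $u = \gcd(v_2,N)$. If such a $\lambda$ exists, both cusps have width $w = N/u$. Moreover, for each sign, $A$ is determined modulo $u$ and $D$ modulo $N/u$.

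For given $A$, $D$ and sign, the local equation of $T_n$ has at most $D$ factors $e^{2\pi iz'/w} - e^{2\pi i\lambda z/w}$. Each of them has order $\min(e_2,e_1A/D)$ along $C$, unless it vanishes identically. So this cusp contributes at most
\[ \sum_{A,D}\frac{\min(De_2,Ae_1)}{AD} \leq (e_1+e_2)\sum_{A,D}\frac{1}{\max(A,D)}. \]
Since $AD \leq N_1$, either $A \leq uN_1/N$ or $D \leq N/u$. In each case that variable takes $\lesssim 1$ values, and the sum over the other variable is $O(\log N)$. Finally, the sum of $e_1+e_2$ over the cusps of $\Gamma_{\gamma}$ is $\lesssim N|C|$.
\end{proof}

\subsection{Positivity}

\begin{thm}\label{NEF}
There is a rational number $\alpha$ with $20/N \leq \alpha \lesssim 1/N$ such that $\frac{\alpha}{2}H - \Lambda$ is nef for every admissible $\Lambda$.
\end{thm}
\begin{proof}
We must show $\Lambda\cdot C \lesssim N|C|$ for every irreducible curve $C$. Both degrees of $\Lambda$ equal some $d_{\Lambda} \lesssim N$, which settles the case of a fiber. Otherwise replace $C$ by the sum of its Galois conjugates, and put $A = |C|$. If $A < A_0$, apply Lemmas \ref{SMALL} and \ref{MODULAR}.

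Suppose $A \geq A_0$. Let $C^0$ and $\Lambda^0$ be the projections of $C$ and $\Lambda$ orthogonal to the two fibers. Adjunction, applied to each component, gives $C^2 \geq -2gA$. Hence
\[ -(C^0)^2 \leq A^2/2+2gA \ll \ell A^2. \]
In the same way, $-(\Lambda^0)^2 \leq 2d_{\Lambda}^2 + 4g\sum c_{n,u}^2\psi(n) \lesssim N^2$. By the Hodge index theorem, $\Lambda\cdot C = d_{\Lambda}A+\Lambda^0\cdot C^0 \lesssim NA$.
\end{proof}

\begin{lemma}\label{SESHADRI}
Let $\ZZ \subset (Y\times Y)(\overline{\Q})$ be a Galois-stable set of at most $\delta^2$ points, with none on a modular curve and at most $N$ on any fiber. Let $\mathcal{E}$ be the exceptional divisor of the blowup of $\ZZ$. If $0 < \mu \leq 1$ and $\mu^2\#\ZZ \leq \delta/\log^3N$, then $\alpha H-\Lambda-\mu\mathcal{E}$ is ample for every admissible $\Lambda$.
\end{lemma}
\begin{proof}
By Theorem \ref{NEF} it suffices to show that $\frac{\alpha}{2}H-2\mu\mathcal{E}$ is nef. That is, we need $4\mu\sum_zn_z \leq \alpha\delta|C|$ for every curve $C$ with multiplicities $n_z$ at the points $z \in \ZZ$. This holds for fibers. Otherwise we again pass to the sum of the conjugates of $C$. If $A = |C| < A_0$, then all $n_z$ vanish by Lemma \ref{SMALL}. If $A \geq A_0$, the genus formula gives $\sum n_z(n_z-1) \leq C^2+2gA \ll \ell A^2$. By Cauchy--Schwarz,
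\[ \textstyle\sum n_z \ll \#\ZZ + A\sqrt{\ell\,\#\ZZ} \ll \ell A\sqrt{\#\ZZ}, \]
which is enough.
\end{proof}

\section{Small Sections}

Let $\Lambda$ be admissible, and put
\[ \beta_{\Lambda}(x,y) = -\langle\Lambda x,y\rangle. \]
This is invariant under Galois and under the diagonal action of $\DD$. Let $m$ be a large and sufficiently divisible integer, and put $k = \alpha m$. We will let $m \to \infty$ with $N$ fixed. We view sections of $kH-m\Lambda$ as rational functions $s$, with norm
\[ \|s\|_v = |s|_v\max(1,|j(x)|_v)^{-k}\max(1,|j(y)|_v)^{-k}. \]
Given $\hh \geq N$, call $z = (x,y) \in (Y\times Y)(\overline{\Q})$ \textbf{$\hh$-bounded} if $z \notin \supp\Lambda$ and both coordinates have height at most $\hh$ and $j \neq 0,1728$.

\subsection{A Liouville Inequality}

\begin{lemma}\label{LIOUVILLE}
Let $s \neq 0$ be a section of $kH-m\Lambda$ defined over $\Q$, with $\sup\|s\|_p \leq 1$ for all $p$ and $\sup\|s\|_{\infty} \leq e^B$. If $s$ vanishes to order $r$ at an $\hh$-bounded point $z$, then
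\[ m\beta_{\Lambda}(z) \leq B + O((k+r)\hh), \]
with an absolute implied constant.
\end{lemma}
\begin{proof}
Put $B_{\infty} = B$ and $B_p = 0$. For fixed general $x'$, the zero divisor of $s(x',\cdot)$ has degree $k\delta$ and contains $m\Lambda x'$. Fact \ref{FACT}b), Lemma \ref{KAPPA} and the inequality $G_v^0 \leq G_v$ give
\begin{equation}\label{JENSEN}
\log\|s(x',y')\|_v + mG_v^0(\Lambda x',y') \leq B_v + k\delta\kappa_v.
\end{equation}
By continuity this holds for all $(x',y') \in Y \times Y$ off $\supp\Lambda$.

Write $z = (x,y)$, and use the two $j$-invariants as coordinates on the polydisc about $z$ of radii $\rho_v(x),\rho_v(y)$ from Lemma \ref{LOCAL}a). There write $s = fs'$, where $f$ is an equation of $m\Lambda$. The function $\log|f|+mG_v^0(\Lambda\cdot,\cdot)$ is harmonic in each variable. So it is constant if $v$ is finite, and if $v$ is infinite its mean on any concentric torus is its value at $z$.

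Let $a \neq 0$ be a Taylor coefficient of $s$ at $z$ of total degree $r$. The corresponding coefficient of $s'$ is $a/f(z)$. At a finite place we bound it by Cauchy's inequality. At an infinite place, we use that the mean of $\log|s'|$ on a torus is at least the mean for its lowest homogeneous part, and that a coefficient of a binary form of degree $r$ is at most $2^r$ times its Mahler measure. Together with (\ref{JENSEN}), this gives
\begin{multline*}
\log|a|_v + mG_v^0(\Lambda x,y) \leq B_v + k\delta\kappa_v + k\log^+|j(x)|_v + k\log^+|j(y)|_v \\ - r\log(\rho_v(x)\rho_v(y)),
\end{multline*}
with an extra $O(k+r)$ at infinite places. Now sum over $v$. By the product formula and Fact \ref{FACT}d), the left side becomes $m\beta_{\Lambda}(z)$. On the right, $\sum_v\log\rho_v(x)^{-1} \ll \hh$, and likewise for $y$.
\end{proof}

\subsection{Siegel's Lemma}
Let $W$ be the $\Q$-vector space of sections of $kH-m\Lambda$ that are invariant under the diagonal action of $\DD$.

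\begin{lemma}\label{CODIM}
There is an absolute constant $0 < c_0 < 1$ with the following property. Let $N^{-1+\eta/2} \leq \theta \leq 1$. For large $m$ there is a subspace $W' \subset W$ of codimension
\[ \lesssim \frac{m^2N}{\theta\hh} \]
whose elements vanish to order at least $c_0\theta m$ at every $\hh$-bounded point $z$ with $\beta_{\Lambda}(z) \geq \theta\hh$.
\end{lemma}
\begin{proof}
Step 1: A basis. Write $j_*\mathcal{O}_X = \bigoplus\mathcal{O}(-e_i)$ over $\Q$. This gives functions $f_i$, independent of $k$, such that the $f_ij^a$ with $0 \leq a \leq k-e_i$ span $H^0(X,kj^*\infty)$. Scale the $f_i$ so that $|f_i|_p \leq \max(1,|j|_p)^{e_i}$ for all $p$, and so that their expansions at the wide cusps lie in $\Z((q))$. Sum the products $(f_ij^a)(x)(f_{i'}j^{a'})(y)$ over $\DD$. From these sums choose a basis of the invariant sections of $kH$.

The basis elements have $\|\cdot\|_p \leq 1$, and $\|\cdot\|_{\infty}$ is bounded independently of $m$. By Cauchy's inequality on $|q| = e^{-2\pi/N}$, their coefficient of $q_1^{r_1}q_2^{r_2}$ at a pair of wide cusps has absolute value at most
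\begin{equation}\label{COEFF}
C(N)\exp\left(O(k)+2\pi(r_1+r_2)/N\right).
\end{equation}

\noindent
Step 2: Equations for $W$. The curve $C_{n,u}$ has a branch $q_2 = q_1^n$ at the pair of wide cusps $(1,u)$. Suppose an invariant section $s = \sum a(r_1,r_2)q_1^{r_1}q_2^{r_2}$ of $kH$ vanishes to order at least $i$ along $C_{n,u}$. Its $i$th derivative in the second variable is then an invariant section of a line bundle of degree $\psi(n)\delta(2k+i/6)$ on the normalization of $C_{n,u}$. The group $\DD$ acts freely on the orbit of our cusp. So this derivative is zero if and only if
\[ \sum_{r_1+nr_2 = r}\binom{r_2}{i}a(r_1,r_2) = 0 \quad\text{for } -kN(1+n) \leq r \leq \frac{\psi(n)\delta(2k+i)}{\#\DD}. \]

We impose these equations for all $n$, $u$ and $i < mc_{n,u}$. There are $\lesssim m$ such triples. Since $kn \lesssim m$ and $in \leq 2m$, each triple gives $\lesssim mN$ equations, and all the indices satisfy $|r_1|,|r_2| \lesssim mN$. The binomial coefficients are $\exp(O(m\log N))$. By (\ref{COEFF}), $W$ is therefore defined by $\lesssim m^2N$ integer linear equations whose coefficients have logarithmic size $\lesssim m$.

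\smallskip\noindent
Step 3. By the Bombieri--Vaaler theorem \cite{BV}, an integer matrix $A$ with independent rows has a kernel basis of integer vectors whose sup norms have product at most $\det(AA^t)^{1/2}$. So $W$ has an integral basis whose logarithmic sup norms have sum $\lesssim m^3N$. Let $W'$ be spanned by those basis vectors with logarithmic sup norm at most $\theta\hh m/4$. Its codimension is as stated. For each of these vectors, Lemma \ref{LIOUVILLE} gives
\[ \theta\hh m \leq \theta\hh m/4 + o(m) + O((\alpha m+r)\hh). \]
Since $\alpha/\theta \to 0$ as $N \to \infty$, we get $r \gg \theta m$.
\end{proof}

\subsection{Points With Very Negative Pairing}

\begin{prop}\label{DIAG}
Let $\Lambda$ be admissible with $c_1 = 0$, and let $x \in Y(\overline{\Q})$ be a non-CM point with $h(x) \geq N^{1+\eta/2}$. Then $\beta_{\Lambda}(x,x) < h(x)/100$.
\end{prop}
\begin{proof}
The only modular curve through $z = (x,x)$ is $\Delta$. It is a component of $T_n$ only when $n = e^2$ with $e \equiv \pm1 \pmod N$. Since $N_1 < (N-1)^2$, we have $z \notin \supp\Lambda$.

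Suppose the claim fails. Apply Lemma \ref{CODIM} with $\hh = h(x)$ and $\theta = 1/100$, and put $r = \lfloor c_0\theta m\rfloor$. Then the map from $W$ to jets of order less than $r$ at $z$ has rank $\lesssim m^2N^{-\eta/2}$.

On the other hand, let $r/4 \leq i < r/2$. The operator $\Lambda+\frac{i+1}{m}\Delta$ is admissible. By Theorem \ref{NEF} and Kodaira vanishing, every section of the restriction of $kH-m\Lambda-i\Delta$ to $\Delta$ extends to $X \times X$. This restriction has degree at least $i(2g-2) > 2g+r\#\DD$. So its sections realize arbitrary jets of order less than $r/2$ on the $\DD$-orbit of $z$. Averaging over $\DD$, we get $\lfloor r/2\rfloor$ elements of $W\otimes\overline{\Q}$ for each $i$, and together they have independent jets of order less than $r$ at $z$. The rank is therefore $\gg m^2$, a contradiction.
\end{proof}

\begin{prop}\label{OFF}
Let $N^{-1+\eta/2} \leq \theta \leq 1$ and $\theta\hh \geq N^{\eta}$. Let $\ZZ$ be a finite set of $\hh$-bounded points, stable under Galois and under $\DD$, whose coordinates have degree at most $N$. Suppose that no point of $\ZZ$ lies on a modular curve, that at most $N$ lie on any fiber, and that $\beta_{\Lambda} \geq \theta\hh$ on $\ZZ$. Then
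\[ \#\ZZ \lesssim \frac{\delta}{\theta^3\hh}. \]
\end{prop}
\begin{proof}
The right side is at most $\delta N^{2-2\eta}$, and each orbit under Galois and $\DD$ has at most $N^3$ points. So, discarding orbits if necessary, it suffices to treat the case $0 < \#\ZZ \leq \delta^2$. Choose a rational number $\mu$ with
\[ \mu^2 \leq \min\left(c_0^2\theta^2,\ \frac{\delta}{\#\ZZ\log^3N}\right) \leq 2\mu^2. \]
By Lemma \ref{SESHADRI} and Serre vanishing, for large $m$ the sections of $kH-m\Lambda$ realize arbitrary jets of order less than $\mu m$ on $\ZZ$. Since $\DD$ acts freely on $\ZZ$, the image of $W$ in these jets has dimension at least $\#\ZZ(\mu m)^2/(2\#\DD)$. The space $W'$ of Lemma \ref{CODIM} maps to zero. Hence
\[ \min(\theta^2\#\ZZ,\ \delta) \lesssim \frac{\delta}{\theta\hh}. \]
As $\theta\hh \geq N^{\eta}$, the minimum must be the first term.
\end{proof}

\section{Proofs of the Main Results}

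\subsection{Proof of the Counting Theorem}
Fix $D_0 \leq N^{1-\eta}$ and $\hh$. Consider the separated closed points with degree in $(D_0/2,D_0]$ and height in $(\hh/2,\hh]$. There are finitely many, by Northcott's theorem. Let $R$ be the number of their $\DD$-orbits, and suppose $R > 0$. By Proposition \ref{RUNGE} these points are not CM, and
\begin{equation}\label{HLOW}
\hh \gg \delta/D_0 \gg N^{1+\eta}.
\end{equation}
Let $\Lambda = \Lambda_0$ be the operator of Proposition \ref{KATO}.

\smallskip\noindent
Step 1: Many pairs of conjugates have very negative pairing. Let $x_1,\ldots,x_d$ be the conjugates of one of our points, and let $h$ be their height. Proposition \ref{SELF}, together with Proposition \ref{DIAG} applied to $\Lambda-\frac12\Delta$, gives
\[ \langle\Lambda x_i,x_i\rangle \geq h/14-h/100 \geq h/20. \]
By Proposition \ref{KATO}, $\sum_{i,i'}\langle\Lambda x_i,x_{i'}\rangle \leq 0$. Therefore
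\begin{equation}\label{EXCESS}
\sum_{i \neq i'}\beta_{\Lambda}(x_i,x_{i'}) \geq dh/20 \geq D_0\hh/80.
\end{equation}

Because the point is separated, no pair $(x_i,x_{i'})$ with $i \neq i'$ lies on a modular curve. For the same reason, the $\DD$-translates of $\{x_1,\ldots,x_d\}$ are pairwise disjoint.

Every term of (\ref{EXCESS}) is less than $\hh$. Otherwise we could apply Proposition \ref{OFF}, with $\theta = 1$, to the orbit of that pair, and obtain $\#\DD \lesssim \delta/\hh \ll N^{1-\eta}$, which is false. The terms less than $\hh/(160D_0)$ contribute at most half of the right side of (\ref{EXCESS}). So there is a power of two $\theta$, with $1/(320D_0) \leq \theta \leq 1$, such that
\[ \#\{(i,i') : i \neq i',\ \beta_{\Lambda}(x_i,x_{i'}) \geq \theta\hh\} \gg \frac{D_0}{\theta\log N}. \]

\noindent
Step 2: Counting. Choose one closed point from each $\DD$-orbit. Some value of $\theta$ works for $\gg R/\log N$ of them. Let $\ZZ$ consist of the corresponding pairs and their diagonal $\DD$-translates. Then
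\[ \#\ZZ \gg \frac{R\,\#\DD\,D_0}{\theta\log^2N}, \]
and each fiber contains at most $D_0$ points of $\ZZ$. By (\ref{HLOW}) we have $\theta\hh \gg \delta/D_0^2 \gg N^{2\eta}$. So Proposition \ref{OFF} applies, and it yields
\begin{equation}\label{FINAL}
R \lesssim \frac{N}{\theta^2D_0\hh} \lesssim \frac{ND_0}{\hh}.
\end{equation}

Since $R \geq 1$, we have $\hh \lesssim ND_0$. Together with Proposition \ref{RUNGE}, this proves the height bounds. Summing (\ref{FINAL}) over dyadic $\hh \gg \delta/D_0$ gives $\lesssim D_0^2/N$, and summing over dyadic $D_0 \leq D$ completes the proof. \qed

\subsection{Proof of the Separated Curve Theorem}
We may assume that $\epsilon$ is small. Take $\eta = \epsilon/(1+\epsilon)$, and take $C$ large. Let $E_{/F}$ be separated, with $[F:\Q] = d \leq D$ and with a rational point of order $N > Cd^{1+\epsilon}$. Then $N$ is large and $d \leq N^{1-\eta}$. The conjugates of $j(E)$ are distinct, so $F = \Q(j(E))$, and we obtain a separated closed point of $Y_1(N)$ of degree $d$.

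Theorem \ref{COUNT} gives $1 \lesssim d^2/N$, so $N = O_{\epsilon}(d^{2+\epsilon})$. It also shows that each $N$ accounts for $\lesssim D^2/N$ Galois orbits of $j$-invariants, since diamond operators preserve $j$. Summing over $N \ll D^{2+\epsilon}$ gives $O_{\epsilon}(D^{2+\epsilon})$. \qed

\subsection{Proof of the Prime Degree Theorem}
By Merel's theorem we may assume $d > 7$. Isogeny of the conjugates of $E$ defines a Galois-invariant equivalence relation on the $d$ embeddings of $F$. Its classes all have the same size, which is $1$ or $d$.

If the size is $d$, then $E$ is a $\Q$-curve. Cremona and Najman \cite[Thm.\ 1.3]{CN} showed that a $\Q$-curve over a field of prime degree $d > 7$ has one of Mazur's fifteen groups as its torsion subgroup.

If the size is $1$, then $E$ is separated and $F = \Q(j(E))$. Since $d$ is odd, $F$ has a real embedding, so the order of $E(F)[\tors]$ is at most twice its exponent. Both parts now follow from Theorem \ref{SEP}. \qed

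\end{document}
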